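\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ind}{ind}

\title[Separatrices in odd dimension]{Real Formal Separatrices of Vector Fields in Odd Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a singular germ of smooth vector field at $(\R^n,0)$, with $n$ odd, has a real formal separatrix unless the orbits tending to the origin fill a set of positive three-dimensional measure. No first integral is assumed, and examples show that the number three is optimal. We also prove that every isolated singularity of an analytic vector field in odd dimension has a characteristic orbit.
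\end{abstract}
\maketitle

\section{Introduction}

Our main result is the following alternative.

\begin{theorem}\label{th:main}
Let $X$ be a germ of $C^\infty$ vector field at $(\R^n,0)$ with $X(0)=0$ and $n$ odd. Then $X$ has a real formal separatrix, or else the set $W^+\cup W^-$ filled by its characteristic orbits has positive three-dimensional Hausdorff measure (non-empty interior if $n=3$). The number three cannot be increased for any odd $n\ge3$, even for polynomial vector fields.
\end{theorem}

Here we fix a closed ball $\B$ centered at the origin, as small as we wish. The set $W^+$ (resp. $W^-$) consists of the points of $\B^*=\B\setminus\{0\}$ whose positive (resp. negative) half-orbit stays in $\B$ and tends to $0$ in such a way that $y/|y|$ converges. A \emph{real formal separatrix} is a non-zero $\gamma\in(t\R[[t]])^n$ such that $\wh X(\gamma)=\lambda\gamma'$ for some $\lambda\in\R[[t]]$, where $\wh X$ is the Taylor series of $X$.

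Mol and Sanz S\'anchez \cite{MS} proved that an analytic vector field at $(\R^3,0)$ with a non-constant analytic first integral has a real formal separatrix, and showed that it may diverge. Their existence theorem is contained in each of the first two items below.

\begin{corollary}\label{cor:integrals}
A vector field as in Theorem~\ref{th:main} has a real formal separatrix in each of the following cases.
\begin{enumerate}[(a)]
\item It has a continuous first integral $f:\B\to\R^k$ whose fiber through $0$ has zero three-dimensional Hausdorff measure. If $n=3$, it suffices that this fiber has empty interior.
\item $n=3$ and $\wh X$ has a non-constant formal first integral.
\item $n=3$ and $X$ preserves a volume form.
\end{enumerate}
\end{corollary}

We deduce Theorem~\ref{th:main} from a statement valid in every dimension. It concerns vector fields that satisfy, near the origin and for some $\ell$, the \L ojasiewicz inequality
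\begin{equation}\label{eq:loj}
|X(y)|\ge|y|^\ell .
\end{equation}
Analytic vector fields with an isolated real singularity are of this kind.

\begin{theorem}\label{th:index}
Let $X$ be a germ of $C^\infty$ vector field at $(\R^n,0)$ with $X(0)=0$, satisfying \eqref{eq:loj}, and let $d$ be its Poincar\'e--Hopf index.
\begin{enumerate}[(i)]
\item If $d\ne1$, then $W^+\neq\emptyset$.
\item If $d\le0$, then $X$ has a real formal separatrix, or else $W^+$ has positive three-dimensional Hausdorff measure (non-empty interior if $n=3$).
\end{enumerate}
\end{theorem}

When $n$ is odd, $-X$ has index $-d$, so both parts apply to $X$ or to $-X$. In particular \emph{an isolated singularity of an analytic vector field in odd dimension always has a characteristic orbit}. For $n>3$ we only bound the measure of $W^+$; we do not prove that it contains a three-dimensional manifold.

We now place these statements among the earlier ones.

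\medskip

\emph{Dimension two.} A complex separatrix always exists \cite{CS}, but a real one need not. An isolated real analytic singularity without real formal separatrix has positive index. This is proved in \cite{MS}, also on singular surfaces, and Theorem~\ref{th:index}(ii) is its $n$-dimensional form. Other planar criteria are given in \cite{CM}.

\medskip

\emph{Dimension three.} G\'omez-Mont and Luengo \cite{GL} found vector fields without separatrices, and some have real coefficients (see \cite{MS}). By Theorem~\ref{th:main}, these have an open set of characteristic orbits. Brunella \cite{Bru} proved that an isolated analytic singularity has an orbit tending to it, a result used in \cite{MS}. Case (b) of Corollary~\ref{cor:integrals} is wider than the analytic case even for analytic $X$, since a formal first integral need not come with a convergent one \cite{BKRR}. A meromorphic first integral, however, is not enough (Section~\ref{sec:examples}).

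\medskip

\emph{Higher dimension.} Examples in \cite{MS} show that one analytic first integral does not force a real formal separatrix if $n\ge4$. Corollary~\ref{cor:integrals}(a) shows that, for odd $n$, such examples need a special fiber of dimension at least three. Separatrices are known to exist for special classes, such as analytic gradients \cite{Mou} and Newton's equation at a non-minimal critical point of an analytic potential \cite{Yuan}. Le Gal and Sanz S\'anchez \cite{LS} showed that a formal separatrix not contained in the formal singular locus is realized by an orbit. To our knowledge, Brunella's theorem had not been extended to odd $n\ge5$.

Kozlov and Treshchev \cite{KT} discussed the conjecture that isolated equilibria of volume-preserving systems in odd dimension are unstable. They proved it under a quasihomogeneous non-degeneracy hypothesis and gave a flat counterexample. A stable equilibrium of such a system is stable in both directions of time, so Theorem~\ref{th:index}(i) proves the conjecture under \eqref{eq:loj}, and in particular for analytic systems.

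\medskip

Here is an outline of the proof. As in \cite{Bru,MS}, we count indices. We do not use reduction of singularities of vector fields, which is available for $n\le3$ \cite{Pan}. In Section~\ref{sec:index} we perturb $X$ to $X-\eps Y$, where $Y\log g-\log g$ is bounded for finitely many prescribed semialgebraic functions $g$. The zeros of the perturbation have total index $d-1$. Letting $\eps\to0$ and prescribing more and more functions, we obtain \emph{limit points}, at which $X$ obeys l'H\^opital's rule. Valuations with this property were studied in \cite{Ros,For,CMR,ADH}.

Section~\ref{sec:fields} contains two results on valued differential fields. In Section~\ref{sec:blocks} they allow us to attach to each limit point a region with transverse faces, to which Wa\.zewski's principle \cite{Waz} applies. A limit point then gives a separatrix, or a three-dimensional set of orbits, or a contribution $+1$ to the index. We conclude in Section~\ref{sec:proof}, and Section~\ref{sec:examples} is devoted to optimality.

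\section{The Poincar\'e--Hopf index and limit points}\label{sec:index}

Until the end of Section~\ref{sec:blocks}, $X$ is as in Theorem~\ref{th:index}, the radius of $\B$ is less than $1$, and \eqref{eq:loj} holds on $\B$. We write $Xf$ for the derivative of $f$ along $X$, and $X_k$ for the Taylor polynomial of degree $k$. Semialgebraic sets and Nash functions are defined over $\R$; we use their basic theory as in \cite{BCR}. Exponents of monomials are always rational.

Let $\GG$ be the set of positive semialgebraic $C^2$ functions on $\R^n\setminus\{0\}$. By a partition of unity, a positive Nash function defined around a closed semialgebraic subset of $\R^n\setminus\{0\}$ agrees near that subset with an element of $\GG$. The letter $\FF$ denotes a finite subset of $\GG$ containing $|y|$. A continuous vector field $Y$ on $\B^*$ is \emph{adapted} to $\FF$ if $Y\log g-\log g$ is bounded for each $g\in\FF$.

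\begin{lemma}\label{lem:adapted}
Every $\FF$ has an adapted vector field.
\end{lemma}

\begin{proof}
We use two theorems of Hironaka \cite[Theorem 0.1 and Corollary 4.9]{BM}. A compact semialgebraic set is the image of a compact analytic manifold by an analytic map. Finitely many analytic functions, not identically zero on any component, become locally monomials times units after composition with a proper surjective analytic map.

Apply them to the closure of the graph over $\B^*$ of the functions $g/(1+g)$, $g\in\FF$, discarding the components that lie over the origin. We obtain a compact analytic manifold $M$ and an analytic map $\pi:M\to\B$ whose image contains $\B^*$. Moreover $M$ is covered by finitely many relatively compact charts $(t_l)$ in which $g\circ\pi=u_g\,t^{m_g}$ wherever $\pi\ne0$. Here $u_g$ is a unit and $m_g$ has integer entries, and the coordinates that occur in $t^{m_g}$ do not vanish where $\pi\neq0$.

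The vector $V=\sum_l t_l\log|t_l|\,\partial/\partial t_l$, with $0\log0=0$, is bounded, and
\[
V\log(g\circ\pi)=\log(g\circ\pi)-\log|u_g|+V\log|u_g| .
\]
Pushing $V$ forward, we find a constant $C$ and, at each point of $\B^*$, a vector $Y$ with $|Y\log g-\log g|<C$ for all $g\in\FF$. This condition is open and convex, so a partition of unity ends the proof.
\end{proof}

Let $Y$ be adapted to $\FF$ and let $\eps>0$. Since $X\log|y|$ is bounded and $Y\log|y|\to-\infty$, the field $X-\eps Y$ points outwards on all sufficiently small spheres. Its zeros therefore form a compact subset of $\B^*$, and they tend uniformly to the origin as $\eps\to0$. For small $\eps$ its degree on $\partial\B$ is $d$. Writing $\ind$ for the total index of the zeros in a set, we get
\begin{equation}\label{eq:total}
\ind(X-\eps Y,\B^*)=d-1 .
\end{equation}

To pass to the limit, we consider elementary extensions $R$ of the structure formed by $\R$ with all its relations and functions. Subsets of $\R^n$ and functions on them extend to $R$, and we keep their names. Let $\OO\subset R$ be a convex subring stable under $\exp$. We write $f\prec g$ if $f/g$ lies in the maximal ideal of $\OO$, and $f\asymp g$ if $f/g$ is a unit of $\OO$. For $f>0$, we have $f\asymp1$ if and only if $\log f\in\OO$. The words \emph{finite} and \emph{infinitesimal} always refer to comparison with real numbers.

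A \emph{limit point} is a point $a\in R^n$, for some pair $(R,\OO)$, such that $0<|a|\prec1$ and, for some $\eps>0$ in $R$,
\begin{equation}\label{eq:limit}
X\log g(a)\in\eps\,(\log g(a)+\OO)\qquad\text{for all }g\in\GG .
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\mathcal S$ be a family of subsets of $\R^n$ such that no limit point belongs to all of them. There are $S_1,\dots,S_k\in\mathcal S$ and a set $\FF$ such that, for every $Y$ adapted to $\FF$ and all small $\eps>0$, the field $X-\eps Y$ has no zero in $\B^*\cap S_1\cap\dots\cap S_k$.
\end{lemma}

\begin{proof}
Otherwise, for each choice of $\FF,S_1,\dots,S_k$ there is a sequence of such zeros with $\eps\to0$. In an ultrapower of $\R$, with $\OO$ the ring of finite elements, this sequence defines a point $a\in\bigcap S_i$ with $0<|a|\prec1$ that satisfies \eqref{eq:limit} for $g\in\FF$. All these conditions are first order in $a,\eps,\OO$. The compactness theorem gives a limit point lying in all members of $\mathcal S$.
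\end{proof}

Let $a$ be a limit point. Taking $g=|y|$ in \eqref{eq:limit} shows that $\eps\log|a|$ is finite. Taking also $g=2|y|+y_i$ shows that $|X(a)|$ is at most a real multiple of $\eps|a|\,|\log|a||$. Hence $\eps\ge|a|^\ell$ by \eqref{eq:loj}.

An element of $R$ is \emph{flat} if its absolute value is smaller than every power of $|a|$. We call $a$ \emph{reduced} if the real closure $K$ of $\R(a)$ in $R$ has no non-zero flat element. In that case, the distance from $a$ to the complement of an open semialgebraic set containing it is at least some power of $|a|$. The \emph{type} of a point is the collection of semialgebraic sets containing it.

\begin{lemma}\label{lem:reduced}
Every limit point $a$ differs by a flat vector from a reduced limit point $\tilde a$, and every open semialgebraic set containing $\tilde a$ contains $a$. Reduced limit points of different types lie in disjoint open semialgebraic sets.
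\end{lemma}

\begin{proof}
The elements of $K$ bounded by a power of $1/|a|$ form a convex subring, whose maximal ideal consists of the flat elements. A maximal subfield of this ring containing $\R$ is real closed and lifts the residue field. Take $\tilde a$ with coordinates in this subfield and $a-\tilde a$ flat. For $g\in\GG$, the derivatives of $\log g$ of orders one and two are bounded by powers of $1/|y|$, and $\eps$ is not flat. So $\tilde a$ satisfies \eqref{eq:limit}. The assertion on open sets follows from the remark on distances.

For two reduced points of different types, some polynomial $P$ is positive at one and not at the other. The sets $\{P>|y|^k\}$ and $\{P<|y|^k\}$ separate them for large $k$.
\end{proof}

Let $a$ be reduced. The elements of $K$ are the values $g(a)$ of Nash functions defined on open semialgebraic sets containing $a$. If $g(a)>0$, then $g$ agrees around $a$ with an element of $\GG$, so \eqref{eq:limit} holds for $g$. If $g(a)=0$, then \eqref{eq:limit} for the functions $g+|y|^k$ shows that $Xg(a)$ is flat.

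Let $\wh K$ be the completion of $K$ for the order with respect to $|a|$. We identify, modulo flat elements, an element of $R$ that is approximated to every order by elements of $K$ with its limit in $\wh K$. This applies to $Xg(a)$, which is approximated by the $X_kg(a)$. Thus $X$ defines a derivation $K\to\wh K$. For positive $f,g\in K$ with $g\prec1$, it satisfies l'H\^opital's rule
\begin{equation}\label{eq:hopital}
Xg<0,\qquad \frac{X\log f}{X\log g}\in\frac{\log f+\OO}{\log g+\OO}.
\end{equation}
A strict inequality in $\wh K$ holds with a margin of some power of $|a|$. Replacing $X$ by a Taylor polynomial, we see that strict inequalities between expressions in Nash functions and their derivatives along $X$, valid in $\wh K$, remain valid on an open semialgebraic set containing $a$.

\section{About valued differential fields}\label{sec:fields}

The first result says that l'H\^opital's rule prevents exponents from accumulating. It is related to the theorems on supports of series solutions in \cite{GS,Can}, and the Claim in its proof adapts Kaplansky's treatment of pseudo-convergent sequences (see \cite{ADH}).

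\begin{proposition}\label{pro:dense}
Let $L\supset\R$ be a real closed field, complete for a non-trivial valuation $v:L^*\to\R$ with convex valuation ring, and having a dense subfield of finite transcendence degree $q$ over $\R$. Let $\delta$ be an $\R$-derivation of $L$ such that
\begin{equation}\label{eq:euler}
\delta f/f+v(f)\ \text{ is infinitesimal for all }f\in L^* .
\end{equation}
Let $\kk\supset\R$ be a lift of the residue field, and let $\xi$ be a tuple of positive elements whose values form a $\Q$-basis of $v(L^*)$. Then every element of $L$ is a series $\sum_m c_m\xi^m$, $c_m\in\kk$, with finitely many terms of value below any given bound.
\end{proposition}

\begin{proof}
These series form a closed subfield $F$ with the same residue field and value group as $L$. Put $\nu(f)=\sup_{g\in F}v(f-g)$. If $f\notin F$, this supremum is finite and is not attained. Note that \eqref{eq:euler} gives $v(\delta f)\ge v(f)$, with equality if $v(f)\ne0$.

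\begin{claim}
If $\rho\in\R$ and $f_0,\dots,f_q\in L$ satisfy $\nu(f_i)\ge\rho$, there are $c_i\in\kk$, not all zero, such that $\nu(\sum c_if_i)>\rho$.
\end{claim}

Suppose that the Claim fails. Dividing by a coefficient of least value and taking residues, we find that
\[
\nu\Big(\sum c_if_i\Big)=\rho+\min v(c_i)\qquad\text{for all }c_i\in F .
\]
This persists if the $f_i$ are slightly moved, so we may take them in the dense subfield. Put $f=(f_0,\dots,f_q)$. We show, by induction on the degree, that for each non-zero polynomial $P$ over $F$ there is $\sigma<\rho$ such that
\[
v(P(g)-P(f))>v(P(f))\qquad\text{for all }g\in F^{q+1}\text{ with }v(g-f)\ge\sigma .
\]
This gives $P(f)\ne0$ for all such $P$, contradicting the definition of $q$.

The assertion is clear for constants. Let $P$ be non-constant, let $\sigma\in v(F^*)$ work for all its non-zero partial derivatives, and put $\mu=\min_iv(\partial_iP(f))$. Let $v(g-f)\ge\tau$, where $\sigma\le\tau<\rho$. The $\partial_iP$ have value at least $\mu$ at all points $g'\in F^{q+1}$ with $v(g'-g)\ge\sigma$. By interpolation, their Taylor coefficients of order $l$ at $g$ have value at least $\mu-l\sigma$. Hence
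\[
P(f)=P(g)+\sum_i\partial_iP(g)(f_i-g_i)+E,\qquad v(E)\ge\mu+2\tau-\sigma .
\]
Taking $2\tau-\sigma>\rho$, we get $\nu(P(f))=\mu+\rho$, and so $v(P(f))<\mu+\rho$. On the other hand $v(P(f)-P(g))\ge\mu+\tau$, which exceeds $v(P(f))$ when $\tau$ is close to $\rho$. This proves the Claim.

Let $p$ be a transcendence basis of $\kk$ over $\R$. On $F$, the derivation $\delta$ is a linear combination of the termwise derivations $\partial/\partial p_i$ and $\xi_l\,\partial/\partial\xi_l$. The coefficients are $\delta p_i$ and $\delta\xi_l/\xi_l$, of non-negative value. Replacing them by their residues gives a derivation $\delta_0$ of $F$ that preserves each line $\kk\xi^m$. For some $\kappa>0$ it satisfies
\[
v(\delta^ig-\delta_0^ig)\ge v(g)+\kappa\qquad(g\in F,\ i\ge0).
\]
By \eqref{eq:euler}, $\delta_0$ is injective on $\kk\xi^m$ for $m\ne0$, so its constants lie in $\kk$.

Now suppose that $f\in L\setminus F$, and put $\rho=\nu(f)$. Subtracting an element of $F$, we may assume that $v(f)>\rho-\kappa$. If $g\in F$ and $v(f-g)\ge\beta$, with $\rho-\kappa<\beta<\rho$, then $v(\delta^if-\delta_0^ig)\ge\beta$. Thus $\nu(\delta^if)\ge\rho$ for all $i$. The Claim gives $c_i\in\kk$, not all zero, and $E\in F$ with $v(\sum c_i\delta^if-E)>\rho$. Consequently
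\[
v(\Lambda g-E)\ge\beta,\qquad\text{where }\Lambda=\sum c_i\delta_0^i .
\]
As $\beta\to\rho$, the terms of $g$ of value less than $\beta$ stabilize. They give infinitely many non-zero terms with distinct values less than $\rho$, since the supremum $\nu(f)$ is not attained. But $E$ has only finitely many terms of value less than $\rho$. So $\Lambda$ annihilates infinitely many terms with distinct values. These are linearly independent over the constants of $\delta_0$, which is impossible for a non-zero linear differential operator.
\end{proof}

The second result is a weak form of the Hukuhara--Turrittin reduction \cite{Tur}, whose real version is used in \cite{LS}. Let $L\supset\R$ be real closed. A square matrix over $L$ or $L[i]$ is \emph{split} if the coordinates can be divided into two groups $w=(w_+,w_-)$, possibly empty, so that the off-diagonal blocks have finite entries and the diagonal blocks satisfy
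\[
A_++A_+^*\ge-C\ \text{ for some real }C,\qquad A_-+A_-^*\le-C\ \text{ for every real }C .
\]
Adding a matrix with finite entries preserves this property.

\begin{proposition}\label{pro:split}
Suppose that $L$ has finitely many convex subrings, and let $\delta$ be an $\R$-derivation of $L$ such that $\delta f/f$ is finite for all $f\ne0$. For each square matrix $A$ over $L$ (resp. $L[i]$) there is an invertible matrix $T$ over the same field such that $(\delta T+TA)T^{-1}$ is split.
\end{proposition}

\begin{proof}
The new matrix is that of the system $\delta w=Aw$ after the change $w\mapsto Tw$. We use induction on the number of convex subrings, the case $L=\R$ being trivial. The largest proper convex subring defines a valuation $v:L^*\to\R$ with $v(\delta f)\ge v(f)$. Elements of positive value are finite, so the conclusion is an open condition on $T$. We may therefore assume that $L$ is complete.

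A composition series puts the system in block triangular form. Multiplying the groups of unknowns by suitable scalars makes the off-diagonal blocks finite and adds finite scalars to the diagonal blocks. So we may assume that the system is irreducible. An irreducible system over $L$ that becomes reducible over $L[i]$ is the real form of an irreducible system over $L[i]$, and the real form of a split matrix is split. So we may assume irreducibility over $L[i]$.

Every non-zero vector is then cyclic. Twisting by a scalar, we reduce to $A=\mu I+A_0$, with $A_0$ a companion matrix of trace zero. We claim that the entries of $A_0$ have non-negative value.

If not, let $\theta\in L[i]$ be an eigenvalue of $A_0$ of least value, so that $v(\theta)<0$. Multiplying the unknowns by successive powers of $\theta$ turns $A_0$ into $\theta A'$, where $A'$ has entries of non-negative value. The residue of $A'$ has trace zero and has $1$ as an eigenvalue, so it has two distinct eigenvalues. After a unimodular change, this residue is block diagonal, with two blocks having disjoint spectra. A graph $w_2=Uw_1$ is invariant if
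\[
A'_{22}U-UA'_{11}=\theta^{-1}\delta U-A'_{21}+UA'_{12}U .
\]
The left side is a bijective isometry in $U$, and the right side is a contraction of the ball $v(U)\ge0$. So there is a solution, contradicting irreducibility.

If $v(\operatorname{Re}\mu)<0$, then $A$ is split, with all coordinates in one group. Otherwise, apply the induction hypothesis to the residue of $(\operatorname{Re}\mu)I+A_0$, with the derivation induced on the residue field, and lift $T$. A lift of a split matrix is split, and the scalar $i\operatorname{Im}\mu$ does not affect Hermitian parts.
\end{proof}

\section{The dynamics near a limit point}\label{sec:blocks}

Fix a reduced limit point $a$. The convex subrings of $K$ containing $\OO\cap K$ form a finite chain
\[
\OO\cap K=\OO_0\subsetneq\OO_1\subsetneq\dots\subsetneq\OO_h=K,\qquad h\ge1 .
\]
Choose real closed lifts $\R\subset K_0\subset\dots\subset K_h=K$ of their residue fields. For $j\ge1$, the ring $\OO_{j-1}\cap K_j$ defines a real-valued valuation $v_j$ on $K_j$, with residue field $K_{j-1}$. Choose:
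\begin{itemize}
\item a transcendence basis $z$ of $K_0$ over $\R$;
\item a tuple $\xi^j$ of positive elements of $K_j$ whose values are positive and form a $\Q$-basis of $v_j(K_j^*)$;
\item a tuple $u^j$ such that $q_j=(z,\xi^1,u^1,\dots,\xi^j,u^j)$ is a transcendence basis of $K_j$.
\end{itemize}
Let $x_j$ be the first entry of $\xi^j$. We take $x_h=|a|$ and normalize $v_j(x_j)=1$. Let $e$ be the length of $z$, and $r\ge1$ the length of $\xi=(\xi^1,\dots,\xi^h)=(\xi_1,\dots,\xi_r)$. Every non-zero element of $\wh K$ is $c\,\xi^m(1+\theta)$ with $c\in K_0$ and $\theta\prec1$. Every $\theta\prec1$ in $\wh K$ is bounded by a positive power of $x_1$.

We represent the entries of $q_h$ by Nash functions, with $x_h=|y|$. They are local coordinates at $a$ on the smallest algebraic set through $a$, which is non-singular there. Adding local equations of this set to $u^h$, we obtain a Nash chart on an open semialgebraic set containing $a$.

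Put
\[
\delta_j=\frac{X}{-X\log x_j},\qquad\text{so that }\delta_jx_j=-x_j .
\]
For positive $f\in K_j$, the difference $\log f/\log x_j-v_j(f)$ is infinitesimal. By \eqref{eq:hopital}, so is $\delta_jf/f+v_j(f)$. Thus $\delta_h$ extends to a derivation of $\wh K$ satisfying \eqref{eq:euler}. For $j<h$, composing $\delta_j$ with the residue map onto $K_j$ gives a derivation of $K_j$, whose extension to the completion $\wh K_j$ satisfies \eqref{eq:euler}. Propositions~\ref{pro:dense} and~\ref{pro:split} therefore apply to every $\wh K_j$.

For $j<h$, the derivation of $K_j$ is given by a Nash vector field $G_j$ in the variables $q_j$. We put $G_h=\delta_h$. There are $\kappa>0$, Nash functions $c_i(z)$, exponents $m_i$, and an open semialgebraic set $\Omega\subset\B^*$ containing $a$, inside the chart, on which
\begin{gather}
x_j<1,\qquad X\log x_j<0,\qquad X\log|y|<-|y|^\ell, \label{eq:signs}\\
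|\delta_jq_j-G_j(q_j)|<x_{j+1}^\kappa\qquad(j<h), \label{eq:model}\\
|\delta_1z|<x_1^\kappa,\qquad |\delta_1(y/|y|)|<x_1^\kappa, \label{eq:drift}\\
X\log\xi_i=c_i(z)\,\xi^{m_i}(1+\theta_i),\qquad|\theta_i|<x_1^\kappa. \label{eq:rates}
\end{gather}
Indeed, all of these hold at $a$. For \eqref{eq:drift}, apply \eqref{eq:hopital} with $g=x_1$ and $f=|z_i|$ or $f=2+y_i/|y|$.

\begin{proposition}\label{pro:separatrix}
If $r=1$, then $X$ has a real formal separatrix.
\end{proposition}

\begin{proof}
Here $h=1$. Write $x=|a|$, $v=v_1$ and $\delta=\delta_1$. By Proposition~\ref{pro:dense}, the elements of $\wh K$ are series in $x$ with coefficients in $K_0$. By \eqref{eq:drift}, the operator $\delta+x\,\partial/\partial x$ raises values by at least $\kappa$. Hence $\delta$ is bijective on the maximal ideal, and every element of $K_0$ is congruent to a constant of $\delta$. So the field $\CC$ of constants is another lift of the residue field. Using Proposition~\ref{pro:dense} again, we expand from now on with coefficients in $\CC$. Then $\delta=-x\,d/dx$.

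We have $\delta a=G(a)$, where $G=-|y|^2\wh X/\langle y,\wh X\rangle$. Put $A=DG(a)$. There is a real $C$ such that
\begin{equation}\label{eq:apriori}
v(\delta w-Aw)\le v(w)+C\qquad\text{for }w\in\wh K^n\text{ with }C\le v(w)<\infty .
\end{equation}
By Proposition~\ref{pro:split}, it suffices to check this when $A$ is split. Let $w_*$ be the longer of $w_+$ and $w_-$. By \eqref{eq:euler}, $\langle\delta w_*,w_*\rangle/|w_*|^2+v(w)$ is infinitesimal. So, if $v(w)$ is large, $\langle Aw-\delta w,w_*\rangle$ is at least $|w_*|^2$ when $w_*=w_+$, and at most $-|w_*|^2$ when $w_*=w_-$. This gives \eqref{eq:apriori}.

Let $b$ be large. Choose a finitely generated extension $\CC_0\subset\CC$ of $\R$ and an integer $q$ such that $F_0=\CC_0((x^{1/q}))$ contains all terms of $a$ of value at most $b$. Define $\pi:\wh K\to F_0$ by deleting the terms with exponent outside $\frac1q\mathbb Z$ and applying a $\CC_0$-linear projection $\CC\to\CC_0$ to the other coefficients. It is $F_0$-linear, commutes with $\delta$, and does not decrease values.

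Put $a_0=\pi a$ and $w=a-a_0$, so that $v(w)>b$. Both $G(a_0)$ and $DG(a_0)$ have entries in $F_0$. Apply $1-\pi$ to the Taylor expansion of the equation $\delta a=G(a)$ at $a_0$, and then replace $DG(a_0)$ by $A$. We get $v(\delta w-Aw)\ge2v(w)-C'$, with $C'$ independent of $b$. For large $b$, \eqref{eq:apriori} forces $w=0$.

Thus $a\in(t\,\CC_0[[t]])^n$, where $x=t^q$, and $\wh X(a)\wedge da/dt=0$. Being ordered and finitely generated, $\CC_0$ is the function field of a variety with non-singular real points. By Baire's theorem, all the coefficients of $a$ are regular at some real point. Evaluating there gives $\gamma\in(t\R[[t]])^n$ with $|\gamma|^2=t^{2q}$ and $\wh X(\gamma)\wedge\gamma'=0$. The quotient $\wh X(\gamma)/\gamma'$ has no pole, because $X(0)=0$.
\end{proof}

We return to arbitrary $r$. For $1\le j\le h+1$ put $P_j=(z,\xi,u^1,\dots,u^{j-1})$, so that $P_{h+1}$ is the whole chart. For $j\le h$, the entries of $P_j(a)$ are algebraically independent. We shall use the following remark.

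\begin{quote}
$(*)$ If a semialgebraic set contains $P_{j+1}(a)$, and is open in case $j=h$, then for some $N$ it contains all points $(P_j(a),u)$ with $|u-u^j(a)|\le x_j^N$.
\end{quote}

For $j=h$ this holds because $a$ is reduced. For $j<h$, expand the polynomials defining the set in powers of $\xi^{j+1},\dots,\xi^h$. The coefficients are non-zero elements of $K_j$, and for large $N$ they change by factors close to $1$. So the dominant terms keep their signs.

Fix $j$, and write $x=x_j$, $u=u^j$ and $q_j=(p,u)$. By Proposition~\ref{pro:dense}, every element of $\wh K_j$ is approximated to any order in $x$ by finite sums of monomials in $\xi^j$ with coefficients in $K_{j-1}$. We regard these sums as Nash functions of $p$ and call them \emph{approximations}.

\begin{lemma}\label{lem:tube}
There are an invertible Nash matrix $T(p)$, a division $w=(w_+,w_-)$ of coordinates, and a constant $C>0$ with the following property. Let $N>0$, let $\phi$ be a sufficiently accurate approximation of $u(a)$, and put $w=T(p)(u-\phi(p))$. Then there is a semialgebraic set $S$ containing $P_j(a)$ such that, at all points of $\Omega$ with $P_j\in S$ and $|w|\le x^C$,
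\begin{equation}\label{eq:tube}
\begin{aligned}
\langle\delta_jw_+,w_+\rangle&\ge-(C|w|+x^N)\,|w_+|,\\
\langle\delta_jw_-,w_-\rangle&\le(C|w|+x^N-N|w_-|)\,|w_-| .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta$ be the derivation of $\wh K_j$, and write $G_j=G=(G_p,G_u)$. We first fix $P_j=P_j(a)$ and let $u$ vary in $R$. On a ball around $u(a)$ whose radius is a suitable power of $x$, the field $G$ and its derivatives of orders one and two are bounded by a power of $1/x$.

The derivations $\partial/\partial p_i$ act termwise on series and lower values by a bounded amount. So $D\phi$ tends to a matrix $\Phi$ over $\wh K_j$ as $\phi\to u(a)$. Let $A$ be the value at $a$ of $\partial_uG_u-\Phi\,\partial_uG_p$.

The derivative of $u-\phi(p)$ along $G$ is $G_u-D\phi\,G_p$. At $a$ it equals $\delta(u(a)-\phi)$, whose value is at least that of $u(a)-\phi$. By Taylor's formula, this derivative is
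\[
A(u-\phi)+O(x^{-C_1}|u-\phi|^2)+O(x^{N'}),
\]
where $C_1$ does not depend on $\phi$, and $N'\to\infty$ as $\phi\to u(a)$.

By Proposition~\ref{pro:split}, choose $T$ with $A'=(\delta T+TA)T^{-1}$ split. We may take its entries to be approximations. The derivative of $T(p)$ along $G$ is $\delta T+O(x^{-C_2}|u-u(a)|)$. Hence, with new constants, the derivative of $w$ along $G$ is
\[
A'w+O(x^{-C_3}|w|^2)+O(x^{N'}).
\]
For large $C$ and $|w|\le x^C$, the quadratic term is at most $|w|$. Since $A'$ is split, \eqref{eq:tube} holds for the derivative along $G$, with $x^{N+1}$ in place of $x^N$, once $\phi$ is accurate enough. The differential of $w$ is bounded by a power of $1/x$. So there is $N''$ such that \eqref{eq:tube} holds for the derivative along any vector within $x^{N''}$ of $G$.

For $j<h$, this last statement is a semialgebraic condition on $P_j$, satisfied by $P_j(a)$. So is the inequality $x_{j+1}^\kappa<x^{N''}$. These two conditions define $S$, and \eqref{eq:model} finishes the proof. For $j=h$ we argue in the same way, using as reference the Nash field $X_k/(-X_k\log|y|)$. By \eqref{eq:signs}, it approximates $\delta_h$ to any prescribed order when $k$ is large.
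\end{proof}

We now construct a \emph{block} $B$ associated with $a$. Let $S_{h+1}$ be the image of $\Omega$ in the chart. Going down from $j=h$ to $j=1$, suppose that an open semialgebraic set $S_{j+1}\ni P_{j+1}(a)$ is given. With the notation of Lemma~\ref{lem:tube}, use $(*)$ to choose $b=b_j\ge2C+2$ such that $S_{j+1}$ contains all $(P_j(a),u)$ with $|T(u-u(a))|\le3x^b$. Choose $N>b+2C+1$ and $\phi$ as in the lemma, with $|T(u(a)-\phi)|\le x^N$.

There is an open semialgebraic set $S_j\subset S$, containing $P_j(a)$, on which $T$ and $\phi$ are defined, $T$ is invertible and $4x^b<x^C$, and over which the set $|w|\le2x^b$ lies in $S_{j+1}$. Put $\omega^j=w/x^b$. Then $(z,\xi,\omega^1,\dots,\omega^h)$ are Nash coordinates around the set
\[
\{(z,\xi)\in S_1,\ |\omega^j_\pm|\le1\text{ for all }j\}\subset\Omega .
\]
On this set, \eqref{eq:tube} and $\delta_jx_j=-x_j$ give
\begin{equation}\label{eq:faces}
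\delta_j\log|\omega^j_+|\ge1\ \text{ where }|\omega^j_+|=1,\qquad
\delta_j\log|\omega^j_-|<0\ \text{ where }|\omega^j_-|=1 .
\end{equation}

It remains to choose a sector inside $S_1$. We may assume that $S_1$ is given by strict polynomial inequalities. At $a$, each of these polynomials has one dominant monomial in $\xi$, with a coefficient depending on $z$. Consider the following finite list of monomials, all $\prec1$ at $a$:
\begin{itemize}
\item the quotients of the other monomials by the dominant one, in each of these polynomials;
\item the $\xi_i$, and the $x_h\xi_i^{\pm\vartheta}$ for a small rational $\vartheta>0$;
\item those quotients $\xi^{m_i-m_{i'}}$ from \eqref{eq:rates} which are $\prec1$.
\end{itemize}
There are multiplicatively independent monomials $\zeta_1,\dots,\zeta_r\prec1$ in which every member of the list has non-negative exponents. To find them, consider the rational cone on which the exponents in the list, viewed as linear forms, are non-negative. Subdivide it into rational simplicial cones and take the equations of the facets of a piece containing $-\log\xi(a)$. By the second item, $|y|=x_h$ has positive exponents in all the $\zeta_l$.

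Write $\zeta_l=\prod_i\xi_i^{n_{li}}$, and let $\xi^m$ be the largest at $a$ of the $\xi^{m_i}$ with $n_{li}\ne0$. By \eqref{eq:rates},
\begin{equation}\label{eq:zeta}
X\log\zeta_l=\xi^m\big(c'_l(z)+O(|\zeta|^{\kappa'})\big)
\end{equation}
for small $\zeta$, locally uniformly in $z$, with $\kappa'>0$ and $c'_l$ a Nash function.

We have $c'_l<0$ at $a$. Indeed, let $j$ be the largest index such that $\xi^j$ occurs in $\zeta_l$. Then $v_j(\zeta_l)\ne0$, so $\log\xi_i/\log\zeta_l$ is finite whenever $n_{li}\ne0$. By \eqref{eq:hopital}, $X\log\zeta_l$ is negative and $X\log\zeta_l\asymp\xi^m$.

Choose a real closed ball $|z-z_0|\le\eta'$ on which the $c'_l$ and the dominant coefficients above have the same signs as at $a$. For sufficiently small $\eta>0$, the block
\[
B=\{|z-z_0|\le\eta',\ \ 0<\zeta_l\le\eta,\ \ |\omega^j_\pm|\le1\ \text{ for all }l,j\}
\]
is contained in $\Omega$ and satisfies \eqref{eq:faces}. Moreover $X\zeta_l<0$ and $x_1^\kappa/\kappa<\eta'/2$ on $B$. The sets $B\cap\{|y|\ge c\}$, $c>0$, are compact. If $e=0$, then $a$ lies in the interior of $B$.

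Let $\omega_\pm=(\omega^1_\pm,\dots,\omega^h_\pm)$, and let $s$ be the total number of coordinates in $(z,\zeta,\omega_-)$. Thus $s\ge e+r$.

\begin{proposition}\label{pro:orbits}
For every value of $(z,\zeta,\omega_-)\in\R^s$ with $|z-z_0|<\eta'/2$, $0<\zeta_l<\eta$ and $|\omega^j_-|<1$, there is a point of $W^+$ with these coordinates whose positive half-orbit stays in $B$.
\end{proposition}

\begin{proof}
While an orbit stays in $B$, the $\zeta_l$ and $x_1$ decrease. By \eqref{eq:drift}, the total variations of $z$ and $y/|y|$ are at most $x_1^\kappa/\kappa<\eta'/2$. By \eqref{eq:faces}, an orbit starting with the given values can therefore leave $B$ only through a face $|\omega^j_+|=1$, and it crosses any such face transversally outwards.

Suppose that all these orbits leave $B$. The exit time is then continuous. The value of $\omega_+$ at the exit point defines a retraction of the product of the balls $|\omega^j_+|\le1$ onto its boundary, which is impossible. So one of the orbits stays in $B$. It tends to $0$ by \eqref{eq:signs}, and $y/|y|$ converges because its variation is finite.
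\end{proof}

In the remaining case we can compute the index.

\begin{proposition}\label{pro:two}
Suppose that $r=s=2$. The block $B$ can be chosen so that:
\begin{enumerate}[(i)]
\item every limit point in $B$ belongs to all open semialgebraic sets containing $a$;
\item there is $\FF$ such that, for $Y$ adapted to $\FF$ and small $\eps$, the field $X-\eps Y$ has no zero on $\partial B\cap\B^*$, and $\ind(X-\eps Y,B)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here $K_0=\R$, and there are no coordinates $z$ or $\omega_-$. If $h=2$, we can take $\zeta=(x_1,x_2/x_1^k)$ with $k$ large. By \eqref{eq:zeta}, the quotient $X\log\zeta_1/X\log\zeta_2$ is a constant times a monomial times $1+O(|\zeta|^{\kappa'})$. By \eqref{eq:hopital}, at $a$ it is asymptotic to $\log\zeta_1/\log\zeta_2$. If $h=1$, this is infinitely close to an irrational number. If $h=2$, it is infinitesimal but larger than every positive power of $x_2$. Hence, for small $\eta$, we have on $B$
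\begin{equation}\label{eq:ratio}
\frac{X\log\zeta_1}{X\log\zeta_2}=c\,\zeta_1^{\mu}(1+\theta),\qquad \theta=O(|\zeta|^{\kappa'}),\quad|\theta|\le\tfrac12 ,
\end{equation}
with $c>0$. Either $h=1$, $\mu=0$ and $c\notin\Q$, or $h=2$ and $\mu>0$.

We begin with an observation. Let $a'\in B$ be a point in some $(R',\OO')$, with $|a'|\prec1$, at which \eqref{eq:limit} holds for $g=\zeta_1,\zeta_2$. \emph{Then $\zeta_1\prec1$ and $\zeta_2\prec1$ at $a'$.} At least one of them is $\prec1$, since $|y|$ is a monomial in $\zeta$. If only $\zeta_2\prec1$, the left side of \eqref{eq:ratio} is $\prec1$, while the right side is $\asymp1$. If only $\zeta_1\prec1$, the left side is outside $\OO'$, while the right side is finite.

(i) Let $a'\in B$ be a limit point. As $B$ is closed in $\R^n\setminus\{0\}$, Lemma~\ref{lem:reduced} allows us to assume that $a'$ is reduced. By the observation, \eqref{eq:hopital} and \eqref{eq:ratio}, the quotient $\log\zeta_1/\log\zeta_2$ is infinitely close to the same real number at $a'$ as at $a$. So the same monomials in $\xi$ are infinitesimal at both points, and $P_1(a')=\xi(a')$ has the type of $P_1(a)$.

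Suppose that $P_j(a')$ has the type of $P_j(a)$. Apply Lemma~\ref{lem:tube} with an arbitrary $N$ and an accurate $\phi$, and write $x=x_j$, $b=b_j$. At $P_j(a)$, and hence at $P_j(a')$, the vector $T\phi$ is within $2x^b$ of the one used to construct $B$. So $|w(a')|\le3x^b\le x^C$.

If $|w(a')|\ge x^N$, then \eqref{eq:tube} gives $\delta_j\log|w|\ge-C-1$ at $a'$. But \eqref{eq:hopital}, applied at $a'$, gives $\delta_j\log|w|\le-b$ up to an infinitesimal. As $b\ge2C+2$, we conclude that $|w(a')|<x^N$.

By $(*)$, any semialgebraic set containing $P_{j+1}(a)$, open if $j=h$, contains the set $|w|\le x^N$ over $P_j(a)$ for suitable $N$ and $\phi$. It then contains the same set over $P_j(a')$, and so it contains $P_{j+1}(a')$. Induction on $j$ proves (i).

(ii) Let $\FF$ contain functions that agree near $B$ with the $\zeta_l$ and the $1+|\omega^j|^2$, and let $Y$ be adapted to $\FF$. In the coordinates $(\zeta,\omega)$ put
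\[
Y_0=\sum_{l=1}^2\zeta_l\log(\zeta_l/\eta)\frac{\partial}{\partial\zeta_l},\qquad Y_t=tY+(1-t)Y_0\quad(0\le t\le1).
\]
The functions $Y_t\log\zeta_l-\log\zeta_l$ and $Y_t|\omega^j|^2$ are bounded on $B$, uniformly in $t$.

For small $\eps$, no field $X-\eps Y_t$ vanishes on $\partial B\cap\B^*$. Otherwise there is a sequence of such zeros with $\eps\to0$, and it tends to the origin. The observation, applied in an ultrapower, shows that $\zeta\to0$ along a subsequence. We may thus assume that the zeros lie on a face $|\omega^j|=1$. At these points $X\log|\omega^j|=O(\eps)$, while $|X\log x_j|/\eps\to\infty$. This contradicts \eqref{eq:faces}.

Fix such an $\eps$. Since $|y|$ is a monomial in $\zeta$, there is $\varrho>0$ such that $(X-\eps Y_t)\log|y|>0$ on $B\cap\{|y|\le\varrho\}$ for all $t$. By homotopy, the required index is that of $X-\eps Y_0$ on $B\cap\{|y|\ge\varrho\}$. In the coordinates $(\log\zeta,\omega)$, this set is the product of a triangle and some balls. The field $Y_0$ is tangent to the faces $\zeta_l=\eta$ and $|\omega^j|=1$. So $X-\eps Y_0$ points inwards along the three sides of the triangle and outwards along the boundaries of the balls. Its index is that of a linear saddle with exactly two negative eigenvalues, namely $1$.
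\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:index}]
If $d\ne1$, then \eqref{eq:total} and Lemmas~\ref{lem:adapted} and~\ref{lem:compact}, with $\mathcal S$ empty, give a limit point. We may take it reduced, and Proposition~\ref{pro:orbits} proves (i).

For (ii), suppose that $d\le0$ and that $X$ has no real formal separatrix. By Proposition~\ref{pro:separatrix}, $s\ge r\ge2$ at every reduced limit point. We show that $s\ge3$ at one of them.

Assume the contrary. For each type of reduced limit point, choose a representative and a block as in Proposition~\ref{pro:two}. By Lemma~\ref{lem:reduced}, the interiors of these blocks contain all limit points. Apply Lemma~\ref{lem:compact} to the complements of the interiors. It gives finitely many blocks $B_1,\dots,B_k$ whose interiors contain all zeros of $X-\eps Y$, provided that $Y$ is adapted to a large enough $\FF$ and $\eps$ is small.

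By Proposition~\ref{pro:two}(i) and the last part of Lemma~\ref{lem:reduced}, no limit point lies in two different blocks. Enlarging $\FF$ by means of Lemma~\ref{lem:compact}, we may assume that no zero does either. Enlarging it once more, we obtain from \eqref{eq:total} and Proposition~\ref{pro:two}(ii)
\[
d-1=\sum_{i=1}^k\ind(X-\eps Y,B_i)=k\ge0,
\]
contrary to $d\le0$.

So there is a block with $s\ge3$. By Proposition~\ref{pro:orbits}, a locally Lipschitz map sends a subset of $W^+$ onto a non-empty open subset of $\R^3$. Thus $W^+$ has positive three-dimensional Hausdorff measure. If $n=3$, then $(z,\zeta,\omega_-)$ is the whole coordinate system, and $W^+$ contains an open set.
\end{proof}

\begin{proof}[Proof of the alternative in Theorem~\ref{th:main}]
Suppose that $X$ has no real formal separatrix. Then $\wh X(\gamma)\ne0$ for every non-zero $\gamma\in(t\R[[t]])^n$. We use the real Nullstellensatz for formal power series \cite[Chapter IV]{Ruiz}: the real radical of an ideal consists of the series vanishing on all real formal arcs on which the ideal vanishes. It gives an identity
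\[
|y|^{4k}+\sum_i\hat g_i^{\,2}=\sum_i\hat h_i\,\wh Xy_i
\]
in $\R[[y]]$. Truncating the $\hat g_i$ and $\hat h_i$ yields \eqref{eq:loj} on a small ball. Since $n$ is odd, one of $X$ and $-X$ has index at most $0$, and Theorem~\ref{th:index}(ii) applies to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integrals}]
Suppose that there is no real formal separatrix. In case (a), $W^+\cup W^-$ lies in the fiber of $f$ through $0$, which contradicts Theorem~\ref{th:main}.

Now let $n=3$. After replacing $X$ by $-X$ if necessary, the proofs above give a block with $s=3$. Proposition~\ref{pro:orbits} then provides an open semialgebraic set $U\subset W^+$, adherent to $0$, whose positive half-orbits stay in the block.

In case (c), fix a ball centered at $0$. The volume of the set of points of $U$ that lie in this ball at time $t$ tends to the volume of $U$, and is at most the volume of the ball. So $U$ has volume zero, which is absurd.

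In case (b), let $\hat f$ be a formal first integral with $\hat f(0)=0$, and let $f_k$ be its truncation of degree $k\ge\ell$. Then $Xf_k=O(|y|^{k+1})$. Integrating along orbits with respect to $\log|y|$ and using \eqref{eq:signs}, we get $f_k=O(|y|^{k+1-\ell})$ on $U$. Hence $\hat f$ vanishes on every analytic arc in $U$ that ends at $0$. By curve selection and \L ojasiewicz's inequality, there are $\gamma$ and $m$ such that $\gamma(t)+t^mc$ is such an arc for all $c\in\R^3$. Differentiating $\hat f(\gamma(t)+t^mc)=0$ with respect to $c$, we find that all derivatives of $\hat f$ vanish on $\gamma$, and so at the origin. Thus $\hat f=0$.
\end{proof}

\section{Examples}\label{sec:examples}

We finish the proof of Theorem~\ref{th:main} by showing that it is optimal. The examples are built from the following vector field.

\begin{example}\label{ex:basic}
On $\R^m$, $m\ge2$, put $\rho=|y|^2$ and
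\[
U=(\rho^2+y_1^2)\frac{\partial}{\partial y_1}+\rho\,y_1\frac{\partial}{\partial y_2},\qquad
Z_m=\rho\,U-2\langle y,U\rangle\sum_{i=1}^my_i\frac{\partial}{\partial y_i}.
\]
As $|Z_m|=\rho|U|\ge\rho^3$, the singularity is isolated. On a sphere, $U$ is homotopic to $\partial/\partial y_1$ through non-vanishing fields, so the index of $Z_m$ is $1+(-1)^m$. The inversion $v=y/\rho$ sends $Z_m$ to a positive multiple of
\[
(1+v_1^2)\frac{\partial}{\partial v_1}+v_1\frac{\partial}{\partial v_2}.
\]

A real formal separatrix would give real Laurent series $v_i(t)$, at least one with a pole, such that $v_i'=0$ for $i\ge3$ and
\[
v_2'=\frac{v_1v_1'}{1+v_1^2}.
\]
If $v_1$ has a pole, the right side has a non-zero residue, which is impossible for a derivative. If $v_1$ has no pole, then no $v_i$ has one. So $Z_m$ has no real formal separatrix.
\end{example}

The field $Z_3$ has the rational first integral $y_3/\rho$, and in particular is tangent to an analytic foliation of codimension one. Neither property, therefore, can replace the hypotheses of Corollary~\ref{cor:integrals}.

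Following the construction in \cite{MS}, add to $Z_m$ the generator of the simultaneous rotation of $p$ further planes. The sum of the squares of the new variables is a first integral. So the resulting polynomial vector field on $\R^{m+2p}$ has no real formal separatrix, and $W^\pm\subset\R^m\times\{0\}$. Its index is that of $Z_m$. With $m=3$, this shows that the number three is optimal in Theorem~\ref{th:main} and in Corollary~\ref{cor:integrals}(a), for every odd $n\ge3$.

The conditions on the index in Theorem~\ref{th:index} are also sharp. For (i), the radial field has index $1$ and $W^+=\emptyset$. For (ii), identify $\R^2$ with $\mathbb C$ and consider $\bar\tau^{\,k-1}Z_2(\tau^k)$, where $k\ge1$. Its index is $k+1$. It has no real formal separatrix, because $\tau\mapsto\tau^k$ sends it to a positive multiple of $Z_2$. Adding rotations to these fields, or taking rotations alone, we obtain in every even dimension and for every $d\ge1$ a polynomial vector field of index $d$ for which both alternatives in (ii) fail. In particular, Theorem~\ref{th:main} holds in no even dimension.

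\end{document}
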